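\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{\textbf{Classification of convex solutions to the power-of-mean curvature flow in a slab}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the convex ancient solutions of the flow by $H^\alpha$ that lie in a slab of $\R^{n+1}$, for every $n\ge2$ and $\frac23<\alpha<1$. No symmetry, compactness or curvature bound is assumed. Once the slab is fixed, these solutions correspond bijectively to the nonzero finite measures on $S^{n-1}$. The correspondence comes from the fact that an exponential of the arrival time is asymptotic, on the middle hyperplane, to a positive solution of $\Delta U=\lambda^2U$. As applications, we find all possible backward limits of such flows, and we classify the complete convex translating solutions over slabs in every dimension.
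\end{abstract}

\section{\textbf{Introduction}}

Convex ancient solutions of the mean curvature flow are of two kinds. By the work of Wang \cite{Wang}, each of them either sweeps out the whole space or stays in a slab. In the plane, the slab solutions are the Angenent oval and the grim reaper \cite{DHS, BLT0}. In higher dimensions there are many more. Bourni, Langford and Tinaglia proved uniqueness of the rotationally symmetric one \cite{BLT1}, and later constructed solutions coming out of polytopes and obtained a partial classification \cite{BLT2}. The translating graphs in $\R^3$ were classified by Spruck and Xiao \cite{SX} and by Hoffman, Ilmanen, Mart\'in and White \cite{HIMW}.

Chen \cite{Chen} extended Wang's dichotomy to curves moving by $\kappa^\alpha$, $\alpha>\frac12$, and raised the problem of classifying the convex ancient solutions of the flow $\partial_tX=-H^\alpha\nu$. For curves and $\frac23<\alpha<1$ this was done by Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{B6}. We know of no classification of slab solutions in higher dimensions when $\alpha<1$. For a related question about flying wings, see \cite[Open Problem 8.2]{TS}. In this paper we give the classification in every dimension, for the same range of powers as in \cite{B6}.

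As in \cite{Chen, Wang}, we study the equation
\begin{equation}\label{eq}
L_\sigma(u)=(\sigma+|Du|^2)^{\frac1{2\alpha}}\operatorname{div}\Big(\frac{Du}{\sqrt{\sigma+|Du|^2}}\Big)=1 .
\end{equation}
For $\sigma=1$ the graph of $u$ is a translating solution. For $\sigma=0$ the level sets $\{u=-t\}$ move by $H^\alpha$, with speed $1/|Du|$. By a \emph{solution} we mean a convex function $u$ on a convex open set of $\R^{n+1}$ whose set of minimum points has empty interior, and which is smooth and satisfies $L_0(u)=1$ off that set. It is \emph{complete} if $u\to+\infty$ at the boundary of its domain. If $u$ is a solution, so is $\ell^{1+\alpha}u(\cdot/\ell)$ for $\ell>0$.

Throughout, $n\ge2$, $\frac23<\alpha<1$ and $x=(y,z)\in\R^n\times\R$. Put
\begin{equation}\label{const}
b=\frac1\alpha-1,\quad w=\int_0^{\pi/2}\frac{d\theta}{\sin^b\theta},\quad w_2=\int_0^{\pi/2}\frac{d\theta}{\sin^{2b}\theta},\quad \lambda=\frac{w}{2\alpha w_2}.
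\end{equation}
Thus $0<b<\frac12$. Let $G$ be the even function with $G(0)=0$ and $G''=(1+G'^2)^{1-b/2}$. Its maximal interval is $(-w,w)$, and for each unit vector $e\in\R^n$ the function $e\cdot y+G(z)$ is a complete solution in the slab $\Sigma=\{|z|<w\}$. For a nonzero finite positive Borel measure $\mu$ on $S^{n-1}$, we set
\[
\phi_\mu(y)=\frac1\lambda\log\int_{S^{n-1}}\exp(\lambda\, e\cdot y)\,d\mu(e).
\]
This function is convex, $|D\phi_\mu|\le1$, and it solves
\begin{equation}\label{eff}
\Delta\phi=\lambda(1-|D\phi|^2).
\end{equation}
If $e\in\supp\mu$, then $\phi_\mu(re)\to\infty$ and $|D\phi_\mu(re)|\to1$ as $r\to\infty$.

If the domain of a solution lies in a slab, a rigid motion and a scaling make $\Sigma$ the smallest slab $\{z_1<z<z_2\}$ containing it. Our main results are the following.

\begin{theorem}
Let $u$ be a complete solution whose domain lies in $\Sigma$ and in no smaller parallel slab. Then the domain is $\Sigma$, and there is exactly one nonzero finite measure $\mu$ on $S^{n-1}$ such that
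\begin{equation}\label{star}
\begin{gathered}
u(\cdot,0)-\phi_\mu\ \text{is bounded, and}\\
u(y_j,0)-\phi_\mu(y_j)\to0\ \text{ whenever }\ |D\phi_\mu(y_j)|\to1 .
\end{gathered}
\end{equation}
\end{theorem}

\begin{theorem}
For every nonzero finite measure $\mu$ on $S^{n-1}$ there is exactly one complete solution $u_\mu$ in $\Sigma$ satisfying \eqref{star}. Moreover, $\mu_j\to\mu$ weakly if and only if $u_{\mu_j}\to u_\mu$ locally uniformly.
\end{theorem}

\begin{corollary}
Let $M_t=\partial\Omega_t$ be a smooth, complete, convex ancient solution of the $H^\alpha$-flow in $\R^{n+1}$ with $H>0$, lying in a slab. After a rigid motion and a parabolic scaling, $M_t=\{u_\mu=-t\}$ for some $\mu$. It is symmetric about $\{z=0\}$. It is compact if and only if $\supp\mu$ lies in no closed hemisphere. As $t\to-\infty$,
\begin{equation}\label{squash}
|t|^{-1}\Omega_t\to\{y:\ e\cdot y\le1\ \text{for all }e\in\supp\mu\}\times\{0\}.
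\end{equation}
\end{corollary}

In particular, every intersection of half-spaces tangent to the unit ball of $\R^n$ is a backward limit, and no other set is. A polytope with $N$ such facets is the limit of exactly an $N$-parameter family of solutions. The solution invariant under all rotations in $y$ is unique up to time translation, but the ball is the limit of an infinite dimensional family.

\begin{corollary}
Consider the complete convex solutions of $L_1(f)=1$ whose domain lies in $\R^{n-1}\times(-\ell w,\ell w)$ and in no smaller parallel slab. There are none if $\ell<1$. If $\ell\ge1$, they correspond bijectively to the nonzero finite measures on $\{e\in S^{n-1}:e_n=\ell^{-\alpha}\}$. In $\R^3$ they are, up to rigid motions, one cylinder for each $\ell\ge1$ and one further solution, a wing, for each $\ell>1$.
\end{corollary}

\emph{Remark 1.} The constant $\lambda$ has the following meaning. Where the outer normal of a level set makes the angle $\theta$ with the $z$-axis, the model solution has speed $\sin\theta$. Raising the speed by a factor $1+\eps$ lowers the half-width by $w\eps/\alpha$, to first order. Adding a horizontal curvature $m\sin\theta$ raises it by $w_2m$. The width is fixed, so $m=2\lambda\eps$, and this is \eqref{eff}. The integral $w_2$ is finite exactly when $\alpha>\frac23$. Slab solutions also exist for $\frac12<\alpha\le\frac23$ (see \cite{Chen, B6}), and we do not classify them. Nor do we treat entire solutions.

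The proof turns this computation into a comparison between \eqref{eq} and \eqref{eff}, by doubling variables \cite{CIL} with penalty functions built from perturbations of $G$. This is in the spirit of Evans' perturbed test function method \cite{Ev}. The main difficulty is that for $\alpha<1$ a level set approaches the walls of the slab only at a polynomial rate, so the expansion in Remark 1 is not uniform near the walls. The role of $G$ as a building block is modelled on \cite{BLT2}. Measures were used to parametrize entire solutions of the Fisher--KPP equation by Hamel and Nadirashvili \cite{HN}.

Section 2 contains the barriers and the proof of Theorem 1. Theorem 2 is proved in Section 3, and the corollaries in Section 4.

\section{\textbf{Proof of Theorem 1}}

With $P_\xi$ the orthogonal projection onto $\xi^\perp$, the equation $L_0(u)=1$ reads
\[
\operatorname{tr}(P_{Du}D^2u)=|Du|^{-b}.
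\]
We use three known results.

First, a smooth bounded uniformly convex domain $\mathcal D$ contracts to a point under the flow and stays uniformly convex \cite{Sc}. So for each $c$ there is a function $u$ on $\overline{\mathcal D}$, equal to $c$ on $\partial\mathcal D$, which is smooth and solves $L_0(u)=1$ away from its single minimum point. We call it an \emph{arrival function}.

Second, by Andrews' Harnack inequality \cite{An}, $t^{\alpha/(1+\alpha)}H^\alpha$ is nondecreasing at a fixed normal for such a flow. Hence $(c-u)^{1/(1+\alpha)}$ is concave.

Third, every positive solution of $\Delta U=\lambda^2U$ on $\R^n$ equals $\exp(\lambda\phi_\mu)$ for a unique $\mu$ \cite{CL}. Note that $\phi$ solves \eqref{eff} if and only if $U=\exp(\lambda\phi)$ solves this linear equation.

\begin{lemma}
Let $u$ be a solution or an arrival function.

(a) No $C^2$ function touches $u$ from above at a minimum point of $u$.

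(b) If a $C^2$ function $\chi$ touches $u$ from below at a point where $D\chi\ne0$, then $L_0(\chi)\le1$ there.

(c) Let $u_j$ be solutions, or arrival functions with boundary values $c_j\to\infty$, which are locally uniformly bounded on a convex open set. Then a subsequence converges locally uniformly to a solution.
\end{lemma}

\emph{Proof.} Comparison with a shrinking sphere gives
\begin{equation}\label{sph}
\max_{\overline B_r(x)}u\ge u(x)+c\,r^{1+\alpha}.
\end{equation}
Since $1+\alpha<2$, this proves (a).

Part (b) is clear away from the minimum set. For $\eta>0$ it holds for $\max(u,\min u+\eta)$. Indeed, at a contact point on the level $\min u+\eta$ we have $|D\chi|\le|Du|$, and the level set of $\chi$ has mean curvature at most that of $u$. Letting $\eta\to0$, we get (b) by the stability of viscosity supersolutions.

In (c), the limit of a subsequence is convex. For arrival functions this holds because the convex function $(1+\alpha)c_j\big(1-(1-u_j/c_j)^{1/(1+\alpha)}\big)$ is $u_j+o(1)$. By \eqref{sph}, the minimum set of the limit has empty interior. Near any other point, $|Du_j|$ is bounded above and below and the level sets are convex Lipschitz graphs. Their mean curvature $|Du_j|^{-1/\alpha}$ is bounded above and below, so they are bounded in $C^{1,1}$. They solve a uniformly parabolic equation that is concave in the second derivatives. The Evans--Krylov and Schauder estimates give smooth convergence there. \qed

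\begin{lemma}
Let $u$ be a complete solution with domain in $\Sigma$, extended by $+\infty$. Let $a\in[-w,w)$, and let $v$ be a Lipschitz solution in a slab containing $\{a\le z\le w\}$ in its interior. Suppose that $v-u$ is bounded above on $\{a\le z\le w\}$ and that $v\le u$ on $\{z=a\}$. Then $v\le u$ on $\{a\le z\le w\}$.
\end{lemma}

\emph{Proof.} Suppose not, and let $K$ be the Lipschitz constant of $v$. For small $\eta,\eta'>0$ we maximize
\[
v(x)-u(x')-\frac{|x-x'|^2}{2\eta}-\eta'\sqrt{1+|y'|^2}
\]
over $a\le z'\le w$ and $x$ near $x'$. The maximum is attained, it is bounded below by a positive constant, and $|x-x'|\le K\eta$. Hence $z'>a$.

By Lemma 1(a), $v$ is smooth at $x$. Put $\xi=Dv(x)=(x-x')/\eta$. Since $0\le D^2v\le I/\eta$, the equation gives $|\xi|^{-b}\le n/\eta$. Now move $x'$ by $h$ and $x$ by $(1+\tau)h$. This gives a function of $h$ touching $u$ from below, with gradient $\xi+O(\eta')$. For fixed $\eta$, Lemma 1(b) yields
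\[
(1+\tau)^2|\xi|^{-b}-n\tau^2/\eta\le|\xi|^{-b}+O(\eta').
\]
Take $\tau=\eta K^{-b}/n$. As $|\xi|\le K$, we get $\tau K^{-b}\le O(\eta')$, which is false for small $\eta'$. \qed

\medskip
Let $u$ be as in Theorem 1, and let $(p,q)$ be a subgradient of $u$ at some point. Suppose $|p|>1$ and put $\ell=|p|^{1/\alpha}$. Then Lemma 2, with $a=-w$, applies to $v=p\cdot y+\ell^{1+\alpha}G(z/\ell)+c$ for every constant $c$, which is absurd. Therefore
\begin{equation}\label{lip}
|D_yu|\le1 .
\end{equation}
Since $u$ is complete, its domain is invariant under translations in $y$, so it is $\Sigma$.

\medskip
We now construct the barriers. Put $\kappa=(1-2b)/8$. We fix, in this order, a small $\delta>0$ depending on $\alpha$, a large $T_0$ and a large $L$. All symbols $O$ and $o$ refer to $T\to\infty$ and are uniform in the other variables. For $T\ge T_0$ and $\theta\in[0,\pi/2]$, let
\begin{gather*}
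s=\sin\theta,\qquad \bar s=s+T^{-2-5\delta},\qquad E=T^{-1-5\delta}\,\bar s^{\,-b-\kappa},\\
\varrho=\bar s^{\,-1-b}\Big(1-\frac\eps\alpha+m\,\bar s^{\,-b}\pm E\Big).
\end{gather*}
We use three sets of parameters.
\[
\begin{array}{c|c|c|c|c|c}
 &\eps&m&\pm&R&W\\ \hline
\mathcal I&T^{-1-\delta}&2\lambda\eps-T^{-1-3\delta}&+&T-T^{-\delta}/\delta&\int_0^{\pi/2}s\varrho\,d\theta\\[2pt]
\mathcal O&T^{-1-\delta}&2\lambda\eps+T^{-1-3\delta}&-&T-T^{-\delta}/\delta&\int_0^{\pi/2}s\varrho\,d\theta\\[2pt]
\mathcal H&0&n/T&+&T&w-T^{-1-4\delta}
\end{array}
\]
In each case $R'=1+\eps$. The formulas
\[
z(\theta)=W-\int_0^\theta\varrho\sin\theta'\,d\theta',\qquad d(\theta)=\int_\theta^{\pi/2}\varrho\cos\theta'\,d\theta'
\]
define a convex arc $(-d,z)$ with normal $(\sin\theta,\cos\theta)$ and radius of curvature $\varrho$. We write it as $d=d_T(z)$. Its support function is
\begin{equation}\label{h}
h(\theta,T)=W\cos\theta-\int_0^{\pi/2}N(\theta,\theta')\,\varrho(\theta',T)\,d\theta',
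\end{equation}
where $N=\min(\sin\theta'\cos\theta,\ \cos\theta'\sin\theta)\le\min(\sin\theta,\sin\theta')$.

For $\mathcal I$ and $\mathcal O$ we have $z(\pi/2)=0$, and the arc extends smoothly by reflection. For $\mathcal H$ we have $z(\pi/2)=-w_2n/T+o(1/T)<0$. With the corresponding parameters, define the following sets of points $(Y,z)\in\R^n\times\R$:
\begin{align*}
\mathcal I_T&=\{|z|\le W,\ |Y|\le R-d_T(|z|)\},\\
\mathcal H_T&=\{0\le z\le W,\ |Y|\le R-d_T(z)\},\\
\mathcal O_T&=\{|z|<w,\ |Y|\le R+d_T(|z|)\}.
\end{align*}
The first two are convex bodies with a flat face at $\theta=0$. As $T$ increases, their boundaries move with normal speed $F=R's+\partial_Th$. The lateral boundary of $\mathcal O_T$ moves with speed $F=R's-\partial_Th$. For $\mathcal O$ we only consider the angles with $z(\theta)\le w$.

We call $\theta$ \emph{deep} if $s\le T^{-6\delta/\kappa}$, and \emph{shallow} otherwise. For deep angles,
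\begin{equation}\label{deep}
E\bar s^{\,1+b}\ge T^{-1+\delta/2}\,\bar s .
\end{equation}

\begin{lemma}
(a) For $\mathcal I$ and $\mathcal O$, $W=w\mp w_2T^{-1-3\delta}+O(T^{-1-5\delta})$. In all three cases $d=o(T)$ and
\begin{gather}
F=(1+\eps)s+|W'|\cos\theta+o\big(|W'|\cos\theta+T^{-1-\delta}s\big),\label{F}\\
\pm\Big(F^{1/\alpha}-\frac1\varrho-m\bar s\Big)\ge\frac12E\bar s^{\,1+b},\label{main}
\end{gather}
with $cT^{-2-4\delta}\le|W'|\le CT^{-2-3\delta}$. For shallow angles, $F/s=1+\eps+O(T^{-3/2})$.

(b) For $\mathcal O$, $F/s\to1$ uniformly, and $d_T(z)\ge cT^b$ when $w-T^{-1-3\delta}\le z<w$.

(c) $\mathcal I_T\cap\{z\ge0\}\subset\mathcal H_T$, and $|Y|\le T+G(z)$ on $\mathcal O_T$.
\end{lemma}

\emph{Proof.} Since $\bar s\ge T^{-2-5\delta}$ and $2b+2\kappa<1$, we have
\begin{equation}\label{small}
T^{-1}\bar s^{\,-b}=o(1),\qquad E=o(1),\qquad T^{-2}\bar s^{\,-2b}=o(E).
\end{equation}
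Consequently $d\le C\bar s^{\,-b}=o(T)$ and
\begin{equation}\label{curv}
\frac1\varrho=\bar s^{\,1+b}\Big(1+\frac\eps\alpha-m\bar s^{\,-b}\mp E+o(E)\Big).
\end{equation}
Also
\[
|\partial_T\varrho|\le C\big(T^{-3-5\delta}\bar s^{\,-2-b}+T^{-2}\bar s^{\,-1-2b}+T^{-2-5\delta}\bar s^{\,-1-2b-\kappa}\big).
\]
As $2b+\kappa<1$, integration gives
\[
\int_0^{\pi/2}s\varrho\,d\theta=w-\frac w\alpha\eps+w_2m+O(T^{-1-5\delta}),
\]
and the differentiated formula holds with error $O(T^{-2-5\delta})$. Since $w/\alpha=2\lambda w_2$, the statements about $W$ and $W'$ follow. Note that $W'>0$ for $\mathcal I$ and $\mathcal H$, and $W'<0$ for $\mathcal O$.

We have $\int N\sin^{-1-2b}\theta'\,d\theta'\le Cs^{1-2b}$. So \eqref{h} and the bound on $\partial_T\varrho$ give
\begin{equation}\label{F2}
F=(1+\eps)s+|W'|\cos\theta+O\big(T^{-2}s^{1-2b}+T^{-2-5\delta}\big).
\end{equation}
This yields the statement for shallow angles. Considering separately the cases $s^{1-2b}\le T^{-5\delta}$ and $s^{1-2b}>T^{-5\delta}$, we see that
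\begin{equation}\label{el}
T^{-1}s^{1-2b}+T^{-1-5\delta}=o\big(T^{-1-4\delta}\cos\theta+T^{-\delta}s\big).
\end{equation}
Dividing by $T$, we obtain \eqref{F}.

Consider $\mathcal I$ or $\mathcal H$. By \eqref{small}, $T^{-2}s^{1-2b}=o(\bar sE)$. Terms of size $T^{-2-5\delta}$ are dominated by $|W'|\cos\theta$ if $\theta\le\pi/4$, and they are $o(\bar sE)$ otherwise. Hence $F\ge(1+\eps)\bar s-o(\bar sE)$ by \eqref{F2}. Together with \eqref{curv}, this proves \eqref{main}.

Consider $\mathcal O$. We have $W-z(\theta)\le Cs^{1-b}$, so $z(\theta)\le w$ forces
\[
s^{1-b}\ge cT^{-1-3\delta}.
\]
Then $T^{-2}=o(s)$. Also $\bar sE\ge cT^{-2-8\delta+\kappa}$, so $T^{-2}=o(\bar sE)$. Thus $F/s\to1$ and $F=(1+\eps)\bar s+o(\bar sE)$, and \eqref{main} follows from \eqref{curv}. In this range $W-z(\theta)\ge cs^{1-b}$ as well. If $z\ge w-T^{-1-3\delta}$, we get $s\le C/T$, and so $d\ge cs^{-b}\ge cT^b$. This proves (b).

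For (c) we compare support functions. We have $\varrho_{\mathcal H}-\varrho_{\mathcal I}\le CT^{-1}s^{-1-2b}$ and $W_{\mathcal H}-W_{\mathcal I}\ge cT^{-1-3\delta}$. Therefore
\[
(Ts+h_{\mathcal H})-(R_{\mathcal I}s+h_{\mathcal I})\ge T^{-\delta}s+cT^{-1-3\delta}\cos\theta-CT^{-1}s^{1-2b}\ge0
\]
by \eqref{el}. This is the first inclusion. The arc $d=G(z)$ corresponds to $\varrho=s^{-1-b}$ and $W=w$; call its support function $h_G$. Since $\varrho_{\mathcal O}\le s^{-1-b}+CT^{-1}s^{-1-2b}$, the same estimate gives $h_{\mathcal O}\ge h_G-(T-R)s$. That is, $R+d_T(z)\le T+G(z)$. \qed

\medskip
By \eqref{F}, $F>0$, so the three families increase with $T$. On $\Sigma$ we define
\begin{align*}
\gamma(Y,z)&=\min\{T\ge T_0:(Y,z)\in\mathcal I_T\},\\
k(Y,z)&=\min\{T\ge T_0:(Y,z)\in\mathcal O_T\}.
\end{align*}
Near a boundary point with $\theta>0$, each of these is the maximum of $T_0$ and a smooth function. The gradient of that function has length $1/F$, and its $Y$-gradient has length $s/F$.

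We also fix a smooth convex even function $\psi_0$ on $\R$ with $\psi_0(r)=r+r^{-\delta}/\delta$ for $r\ge2$, and set $\psi(Y)=L\psi_0(|Y|/L)$. Then $\psi\ge|Y|$, $|D\psi|<1$ and $0\le\Delta\psi\le C/L$. For $|Y|\ge2L$,
\begin{equation}\label{psi}
1-|D\psi|=(L/|Y|)^{1+\delta},\qquad \psi_{rr}=(1+\delta)\frac{1-|D\psi|}{|Y|}.
\end{equation}

\begin{lemma}
Let $u$ be a complete solution in $\Sigma$. Then for all $y,Y\in\R^n$ and $|z|<w$,
\begin{gather}
u(y+Y,z)\le u(y,0)+\gamma(Y,z),\label{up0}\\
u(y+Y,0)\le u(y,z)+k(Y,z),\label{low0}\\
|u_z(y,z)|\le C(w-|z|)^{-1-\frac1{1+4\delta}}.\label{grad}
\end{gather}
\end{lemma}

\emph{Proof.} By reflection we may assume $z\ge0$. For \eqref{up0}, take $y=0$ and $u(0)=0$. Let $\ell>1$ and $a<w$ be close to $1$ and $w$. Let $Q_T$ be the part above $\{z=0\}$ of the set $\ell\mathcal H_T$ lowered by $\ell w-a$. By \eqref{lip}, $u\le\ell T$ on the base of $Q_T$, and $u\le\ell T+C(a,u)$ on all of $Q_T$. So $u<\ell^{1+\alpha}T$ on $Q_T$ for large $T$.

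Suppose this inequality fails for some $T\ge T_0$, and take the largest such $T$. Then a smooth level set of $u$ touches $Q_T$ from outside at a point with $z>0$, and its speed there is at least $\ell^{-\alpha}F$. The point is not on the closed flat face, because the level set has $H>0$. At any other point, \eqref{main} gives
\[
\ell H\le\frac1\varrho+\frac{(n-1)s}{R-d}\le\frac1\varrho+m\bar s<F^{1/\alpha}.
\]
This is a contradiction. Letting $\ell\to1$ and $a\to w$, we find that $u\le T$ on $\mathcal H_T$. Now \eqref{up0} follows from Lemma 3(c).

Taking $Y=0$ in $\mathcal H_T$, we also obtain
\begin{equation}\label{osc}
-C\le u(y,z)-u(y,0)\le C(w-|z|)^{-\frac1{1+4\delta}},
\end{equation}
where the lower bound follows from the upper bound by convexity. Convexity then gives \eqref{grad}. The constant in \eqref{osc} depends only on $n$ and $\alpha$, and we are free to increase $T_0$ after it has been fixed.

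For \eqref{low0}, put $y_0=y+Y$ and $T=k(Y,z)$. Let $p$ be a subgradient of $u(\cdot,0)$ at $y_0$, and put $\beta=1-|p|\ge0$. By Lemma 3,
\[
|Y|\le T+d,\qquad\text{where } d=\min(G(z),d_T(z))=o(T).
\]
Fix a small constant $\beta_0>0$. If $\beta\ge\beta_0$, then \eqref{osc} gives $u(y_0,0)-u(y,z)\le(1-\beta_0)(T+d)+C\le T$.

Let $\beta<\beta_0$ and $\ell=|p|^{1/\alpha}$. Apply Lemma 2 with $a=0$ to
\[
v=u(y_0,0)+p\cdot(y-y_0)+\ell^{1+\alpha}\Big[G\Big(w-\frac{w+\eta-z}\ell\Big)-G\Big(w-\frac{w+\eta}\ell\Big)\Big],
\]
and let $\eta\to0$. The difference $v-u$ is bounded above by \eqref{osc}. Near $z=w$ we have $G'=\cot\theta$, $w-z\asymp s^{1-b}$ and $G\asymp s^{-b}$, so $(w-z)|G'|\le C(1+G)$. Hence the last term of $v$, at $\eta=0$, is at least $(1-C\beta)G(z)-C\beta$. It follows that
\[
u(y_0,0)-u(y,z)\le(1-\beta)(T+d)-(1-C\beta)d+C\beta\le T-\beta(T-Cd-C)\le T. \qed
\]

Applying \eqref{up0} to $e\cdot y+G(z)$, and recalling Lemma 3(c), we get
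\begin{equation}\label{ker}
\gamma(Y,z)\ge|Y|+G(z),\qquad k(Y,z)\ge|Y|-G(z).
\end{equation}

The next lemma links the two equations. For functions $u$ and $\phi$, set
\begin{align*}
\Psi_1(y,Y_1,Y,z)&=u(y+Y_1+Y,z)-\phi(y)-\psi(Y_1)-\gamma(Y,z),\\
\Psi_2(y,Y_1,Y,z)&=\phi(y+Y_1+Y)-u(y,z)-\psi(Y_1)-k(Y,z).
\end{align*}

\begin{lemma}
Let $u$ be a solution or an arrival function, with domain in $\Sigma$, and let $\phi$ be of class $C^2$.

(a) $\Psi_1$ has no local maximum at which $D^2\phi\ge0$ and $\Delta\phi\le\lambda(1-|D\phi|^2)$.

(b) $\Psi_2$ has no local maximum at which $\Delta\phi\ge\lambda(1-|D\phi|^2)$.
\end{lemma}

\emph{Proof of (a).} Suppose there is such a maximum. Put $x=(y+Y_1+Y,z)$ and $T=\gamma(Y,z)$. Near $x$ we have $u\le u(x)$ on a translate of $\mathcal I_T$. So $x$ is not a minimum point of $u$, and the level set through $x$ touches this translate from outside. The contact is not on a closed flat face, since $H>0$.

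Let $F_u=1/|Du(x)|$. Then $F_u=F$ if $T>T_0$, and $F_u\ge F$ if $T=T_0$. Also
\[
p:=D_yu(x)=D\phi(y)=D\psi(Y_1)
\]
is nonzero and parallel to $Y$ and $Y_1$. Choose coordinates with $p$ along the $n$th axis, and let $\Pi=\sum_{i<n}u_{ii}(x)$. Comparing curvatures at the contact point,
\begin{equation}\label{A1}
F_u^{1/\alpha}\le\frac1\varrho+F_u\Pi,\qquad F_u\Pi\le\frac{(n-1)s}{|Y|}\le\frac{ns}T .
\end{equation}
For a deep angle this contradicts \eqref{main} and \eqref{deep}. So the angle is shallow.

Next we move $y$ and $Y_1$ in the $i$th direction in the proportion $(1-\tau):\tau$. Summing over $i<n$, we obtain for every $\tau$
\begin{equation}\label{A2}
\Pi\le(1-\tau)^2A+\tau^2K,
\end{equation}
where $A=\lambda(1-|p|^2)$ and $K=(n-1)|p|/|Y_1|\le\Delta\psi(Y_1)$.

If $T=T_0$, take $\tau=1$, so that $\Pi\le C/L$. By \eqref{main}, $F^{1/\alpha}-1/\varrho$ is bounded below by a positive constant, and $F_u\ge F\ge T_0^{-6\delta/\kappa}$. So \eqref{A1} fails once $L$ is large.

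If $T>T_0$, then $|p|=s/F$, and Lemma 3(a) gives
\begin{equation}\label{A3}
1-|p|=\eps+O(T^{-3/2}),\qquad \lambda(1-|p|^2)=2\lambda\eps+O(T^{-3/2}).
\end{equation}
By \eqref{psi}, $|Y_1|\ge T$, so $K\le n/T$. Minimizing \eqref{A2} in $\tau$, we find
\[
\Pi\le A-\frac{A^2}{A+K}\le2\lambda\eps-cT^{-1-2\delta}<m .
\]
On the other hand, \eqref{main} and \eqref{A1} give $F\Pi\ge ms+\frac12Es^{1+b}$. Since $F\le(1+2\eps)s$ and $Es^b\ge cT^{-1-5\delta}$, this implies $\Pi\ge m$. We have a contradiction.

\medskip
\emph{Proof of (b).} At such a maximum, $p:=D\phi=D\psi(Y_1)$ and $D^2\phi\le D^2\psi(Y_1)$. By \eqref{F}, there is a small $\eps_0>0$, independent of $L$, such that $s/F\le1-\eps_0$ when $T=T_0$. Since
\[
\lambda(1-|p|^2)\le\Delta\psi\le C/L,
\]
we have $|p|>1-\eps_0$ for large $L$. Now $\phi$ touches $k(\cdot,z)$ from below, after a translation. Hence $T=k(Y,z)>T_0$, $|p|=s/F$, and $p$ is parallel to $Y$ and $Y_1$.

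Put $p$ along the $n$th axis and let $K=(n-1)|p|/|Y_1|$. By \eqref{psi},
\begin{equation}\label{B1}
A:=\sum_{i<n}\phi_{ii}\ge\lambda(1-|p|^2)-\frac{2(1-|p|)}{|Y_1|}>0 .
\end{equation}
Let $\tau=\min(1,A/K)$. Move $y$ by $(\zeta',\zeta_n)$, $Y$ by $(0,-\zeta_n)$ and $Y_1$ by $(\tau\zeta',0)$, and let $z$ vary. Then $\phi-\psi-k$ becomes a function $\chi(\zeta,z)$ which touches $u$ from below, up to a constant. It satisfies $|D\chi|=1/F$. Its level curve in the $(\zeta_n,z)$-plane is a translate of the arc $\zeta_n=-d_T(|z|)$, of curvature $1/\varrho$. Moreover
\[
\Pi:=\sum_{i<n}\chi_{ii}=(1+\tau)^2A-\tau^2K\ge A+\tau A>0 .
\]
Lemma 1(b) gives $1/\varrho+F\Pi\le F^{1/\alpha}$. So by \eqref{main},
\[
F\Pi\le m\bar s-\tfrac12E\bar s^{\,1+b}.
\]
For a deep angle the right side is negative by \eqref{deep}, which is impossible. For a shallow angle we get $\Pi\le m$, since $F\ge s$. But then \eqref{A3} holds and $|Y_1|\ge T$. Thus $A\ge2\lambda\eps-O(T^{-3/2})$ by \eqref{B1}, and $K\le n/T$. Hence
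\[
\Pi\ge A+\min(A,A^2/K)\ge2\lambda\eps+cT^{-1-2\delta}>m,
\]
a contradiction. \qed

\begin{lemma}
Let $u$ be a complete solution in $\Sigma$. There is a measure $\mu$ such that, with $\phi=\phi_\mu$,
\begin{equation}\label{key}
\Psi_1\le0\quad\text{and}\quad\Psi_2\le0\quad\text{everywhere.}
\end{equation}
\end{lemma}

\emph{Proof.} Let $B\subset\R^n$ be a ball. Solve $\Delta U=\lambda^2U$ in $B$ with $U=\exp(\lambda u(\cdot,0))$ on $\partial B$. For small $\eta>0$, let $\phi_\pm=\lambda^{-1}\log(U\pm\eta)$. There is $c_\eta>0$ such that
\begin{equation}\label{strict}
\pm\big(\lambda(1-|D\phi_\pm|^2)-\Delta\phi_\pm\big)\ge c_\eta\quad\text{in }B .
\end{equation}

\emph{Claim 1: with $\phi=\phi_+$, we have $\Psi_1\le0$ whenever $y\in\overline B$.}

Suppose not. For large $T_1$, the maximum of $\Psi_1$ over $y\in\overline B$, $|Y_1|\le T_1$ and $(Y,z)\in\mathcal I_{T_1}$ is positive. By \eqref{lip} and \eqref{up0}, it is attained with $y$ in the interior of $B$. As in Lemma 5(a), $u$ is smooth at the corresponding point, and $p=D\phi_+=D_yu$. Since $u$ is convex, $D^2\phi_+\ge0$. Then \eqref{strict} shows that $|p|\le1-c$, with $c>0$ independent of $T_1$.

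If $|Y_1|=T_1$, an inward variation gives $|p|\ge|D\psi(Y_1)|$, which tends to $1$ as $T_1\to\infty$. If $\gamma(Y,z)=T_1$, the level set of $u$ has the same normal as $\mathcal I_{T_1}$, and an inward variation gives $|Du|\ge1/F$. On $\mathcal I_{T_1}$ we have $w-|z|\ge cT_1^{-1-3\delta}$, so \eqref{grad} gives $|Du|=o(T_1^{2+3\delta})$. Hence $|W'|=o(F)$, and \eqref{F} yields $|p|\ge s/F\to1$.

So for large $T_1$ neither constraint is active. This contradicts Lemma 5(a).

\medskip
\emph{Claim 2: with $\phi=\phi_-$, we have $\Psi_2\le0$ whenever $y+Y_1+Y\in\overline B$.}

For large $T_1$, define
\begin{align*}
f(y')&=\min\{u(y'-Y,z)+k(Y,z):\ k(Y,z)\le T_1\},\\
g(y'')&=\inf_{Y_1}\big(f(y''-Y_1)+\psi(Y_1)\big).
\end{align*}
The minimum is attained because $u$ is complete. By \eqref{lip} and \eqref{low0}, both functions are $1$-Lipschitz and at least $u(\cdot,0)$. If the claim fails, then for large $T_1$ the function $\phi_--g$ has a positive maximum at an interior point $y''$ of $B$.

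Suppose the infimum defining $g(y'')$ is not attained. Then a minimizing sequence tends to infinity, and we get $g(y''+\zeta)\le g(y'')+e\cdot\zeta$ for some unit vector $e$ and all $\zeta$. So $|D\phi_-|=1$ and $\Delta\phi_-\le0$ at $y''$, contrary to \eqref{strict}.

Hence the infimum is attained at some $Y_1$, and \eqref{strict} gives $\Delta\psi(Y_1)\ge c_\eta$. Thus $Y_1$ is bounded independently of $T_1$, and $|D\phi_-(y'')|=|D\psi(Y_1)|\le1-c$. If $k(Y,z)=T_1$ at the minimum point, moving $Y$ inward gives $|D\phi_-(y'')|\ge s/F$. This tends to $1$ by Lemma 3(b). So for large $T_1$ we have a local maximum of $\Psi_2$, contrary to Lemma 5(b).

\medskip
Let $\eta\to0$. Taking $Y=Y_1=0$ and $z=0$ in the two claims, we see that $|\lambda^{-1}\log U-u(\cdot,0)|\le C$ in $B$, with $C$ independent of $B$. As $B$ increases to $\R^n$, a subsequence of the functions $U$ converges to a positive solution of $\Delta U=\lambda^2U$ on $\R^n$. It equals $\exp(\lambda\phi_\mu)$ for some $\mu$, and \eqref{key} holds in the limit. \qed

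\begin{lemma}
Let $u$ be any function on $\Sigma$ satisfying \eqref{key} with $\phi=\phi_\mu$. Then \eqref{star} holds. Moreover, $u-\phi_\mu$ is bounded on each slab $\{|z|\le a\}$ with $a<w$, and it tends to $+\infty$ as $|z|\to w$. These statements are uniform in $y$, $u$ and $\mu$.
\end{lemma}

\emph{Proof.} Boundedness follows by taking $Y=Y_1=0$. The functions $\psi(Y)$, $\gamma(Y,0)$ and $k(Y,0)$ are at most $|Y|+C(1+|Y|)^{-\delta}$. So for every unit vector $e$ and every $r\ge1$,
\[
\phi(y+re)-r-Cr^{-\delta}\le u(y,0)\le\phi(y-re)+r+Cr^{-\delta}.
\]
Write $D\phi(y)=(1-\beta)e$ with $\beta\ge0$. By convexity, $\phi(y+re)\ge\phi(y)+r-\beta r$. Let $\mu_y$ be the probability measure proportional to $\exp(\lambda\omega\cdot y)\,d\mu(\omega)$. Its barycenter is $D\phi(y)$, so
\begin{align*}
\exp\big(\lambda(\phi(y-re)-\phi(y)+r)\big)&=\int\exp\big(\lambda r(1-\omega\cdot e)\big)\,d\mu_y(\omega)\\
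&\le1+\beta\exp(2\lambda r).
\end{align*}
Letting first $\beta\to0$ and then $r\to\infty$, we obtain \eqref{star}.

The mean of $\exp(\lambda\phi)$ over the sphere of radius $r\ge2$ about $y$ is at least $c\,r^{-(n-1)/2}\exp(\lambda r+\lambda\phi(y))$. So there is $Y$ with $|Y|=r$ and $\phi(y+Y)\ge\phi(y)+r-C\log r$. Suppose $w-|z|\le T^{-1-3\delta}$, and take $r=R(T)+d_T(|z|)$ for the family $\mathcal O$. Then $k(Y,z)=T$. By $\Psi_2\le0$ and Lemma 3(b),
\[
u(y,z)-\phi(y)\ge cT^b-C\log T,
\]
which tends to infinity. \qed

\medskip
\emph{Proof of Theorem 1.} We have seen that the domain is $\Sigma$, and Lemmas 6 and 7 give a measure satisfying \eqref{star}. Suppose that $\mu$ and $\mu'$ both satisfy \eqref{star}. Then $S=\sup(\phi_\mu-\phi_{\mu'})$ is finite. Translate along a maximizing sequence $y_j$ and subtract $\phi_\mu(y_j)$. A subsequence converges smoothly to two solutions $\hat\phi,\hat\phi'$ of \eqref{eff} whose difference attains its maximum $S$. By the strong maximum principle, $\hat\phi-\hat\phi'\equiv S$.

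Since $\sup|D\hat\phi|=1$, a diagonal argument gives a sequence of points along which $|D\phi_\mu|\to1$, $|D\phi_{\mu'}|\to1$ and $\phi_\mu-\phi_{\mu'}\to S$. By \eqref{star}, $S=0$. Exchanging the two measures, we get $\phi_\mu=\phi_{\mu'}$, and so $\mu=\mu'$. \qed

\section{\textbf{Proof of Theorem 2}}

By Theorem 1 and Lemmas 6 and 7, a complete solution in $\Sigma$ satisfies \eqref{star} if and only if it satisfies \eqref{key} with $\phi=\phi_\mu$. The advantage of \eqref{key} is that it is preserved by limits and by simultaneous translations of $u$ and $\phi$.

\medskip
\emph{Uniqueness.} Let $u_1$ and $u_2$ satisfy \eqref{key} with the same $\phi$. By Lemma 7 and convexity, there is $a\in(0,w)$ such that $\partial_zu_2\ge1$ on $\{z=a\}$. The number
\[
S=\sup_{\{z=a\}}(u_1-u_2)
\]
is finite. By \eqref{lip} and \eqref{grad}, for small $\eta>0$ the function $v=u_1(y,z-\eta)-S-C\eta$ is Lipschitz in a slab around $\{a\le z\le w\}$, and $v\le u_2$ on $\{z=a\}$. By Lemma 7, $v-u_2$ is bounded above there. So Lemma 2 gives $v\le u_2$ for $z\ge a$. We let $\eta\to0$ and argue in the same way for $z\le a$. The result is that $u_1-u_2\le S$ in $\Sigma$.

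Choose $y_j$ with $(u_1-u_2)(y_j,a)\to S$. Translate $u_1$, $u_2$ and $\phi$ by $y_j$, and subtract $\phi(y_j)$. By Lemmas 1(c) and 7, a subsequence converges to complete solutions $\hat u_1,\hat u_2$ and a function $\hat\phi=\phi_{\hat\mu}$, which still satisfy \eqref{key}. The function $\hat u_1-\hat u_2$ attains its maximum $S$ at $(0,a)$, and this is not a minimum point of $\hat u_2$.

Thus the flows given by the level sets of $\hat u_1-S$ and $\hat u_2$ lie on one side of each other and touch at a smooth point. The level sets are connected. Indeed, they bound convex sets, and these are not slabs because $\hat\phi$ is unbounded above. By the strong maximum principle, the two flows coincide at the time of contact and at all earlier times. That is,
\[
\hat u_1-\hat u_2=S\quad\text{on }\{\hat u_2\ge\hat u_2(0,a)\}.
\]
For $e\in\supp\hat\mu$, the points $(re,0)$ lie in this set when $r$ is large, and $|D\hat\phi(re)|\to1$. So \eqref{star} forces $S=0$. Hence $u_1\le u_2$, and by symmetry $u_1=u_2$.

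\medskip
\emph{Existence.} First let $\mu$ have a smooth positive density, and put $\phi=\phi_\mu$. Then $D^2\phi>0$ and
\begin{equation}\label{coer}
\phi(y)\to+\infty,\qquad\phi(y)-|y|\to-\infty\qquad\text{as }|y|\to\infty .
\end{equation}
For large $j$, the set $\mathcal D_j=\{\phi(y)+G(z)<j\}$ is smooth, bounded and uniformly convex, and its closure lies in $\Sigma$. Let $u_j$ be its arrival function with boundary value $j$.

Consider $\Psi_1$ and $\Psi_2$ for the pair $u_j,\phi$, with the argument of $u_j$ in $\overline{\mathcal D}_j$. Both attain their maxima, by \eqref{ker} and \eqref{coer}. On $\partial\mathcal D_j$ we have $u_j=\phi+G$. Since $|D\phi|\le1$ and $\psi\ge|Y_1|$, it follows from \eqref{ker} that $\Psi_1\le0$ and $\Psi_2\le0$ when the argument of $u_j$ is on $\partial\mathcal D_j$. Lemma 5 rules out an interior maximum. So \eqref{key} holds for $u_j$ in $\mathcal D_j$.

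In particular, the functions $u_j$ are locally uniformly bounded in $\Sigma$. By Lemma 1(c), a subsequence converges to a solution satisfying \eqref{key}. It is complete by Lemma 7.

Now let $\mu$ be arbitrary, and let $\mu_j\to\mu$ weakly, where the $\mu_j$ have smooth positive densities. Then $\phi_{\mu_j}\to\phi_\mu$ locally uniformly. By Lemmas 1(c) and 7, a subsequence of $u_{\mu_j}$ converges to a complete solution satisfying \eqref{key} with $\phi=\phi_\mu$.

\medskip
\emph{Continuity.} The last argument applies to any weakly convergent sequence, and by uniqueness the whole sequence $u_{\mu_j}$ converges to $u_\mu$. Conversely, suppose that $u_{\mu_j}\to u_\mu$. By Lemma 7, the masses $\exp(\lambda\phi_{\mu_j}(0))$ are bounded above and away from zero. Any weak limit $\mu'$ of a subsequence satisfies $u_{\mu'}=u_\mu$, so $\mu'=\mu$ by Theorem 1. \qed

\medskip
\emph{Remark 2.} Uniqueness shows that $u_\mu$ is even in $z$, and that it inherits every orthogonal symmetry of $\mu$. It also gives the rule
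\begin{equation}\label{rule}
u_\mu(y+y_0,z)+c=u_{\mu'}(y,z),\qquad d\mu'(e)=\exp\big(\lambda(c+e\cdot y_0)\big)\,d\mu(e).
\end{equation}

\section{\textbf{Proof of Corollaries 1 and 2}}

\emph{Proof of Corollary 1.} We first show that the $M_t$ are level sets of a complete solution. Fix a time $t_0$, and exhaust $\Omega_{t_0}$ by an increasing sequence of smooth bounded uniformly convex domains $\mathcal D_j$. Let $\mathcal D_{j,t}$ be their evolutions from time $t_0$. By the avoidance principle, $\mathcal D_{j,t}\subset\Omega_t$.

We claim that these sets exhaust $\Omega_t$. We use the theory of Ishii and Souganidis \cite{IS}, which gives existence, stability and comparison for bounded viscosity solutions of the level set equation with uniformly continuous initial data, for noncompact hypersurfaces. It shows that $\bigcup_j\mathcal D_{j,t}$ is the generalized evolution of the open set $\Omega_{t_0}$. Shrink the flow $\Omega_t$ parabolically by a factor $\ell<1$, about an interior point at time $t_0$. By convexity, the shrunken set starts at a positive distance from $M_{t_0}$. So by comparison it stays inside $\bigcup_j\mathcal D_{j,t}$. Letting $\ell\to1$ proves the claim.

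Let $u_j$ be the arrival function of $\mathcal D_j$ with boundary value $-t_0$. These functions decrease to a limit $u$, and $\{u<-t\}=\Omega_t$ for as long as the given flow is defined. The function $(-t_0-u)^{1/(1+\alpha)}$ is concave. It is finite at some points because $H>0$, so it is finite and continuous on $\Omega_{t_0}$. Any two exhaustions are interlaced, so $u$ does not depend on the choice of $\mathcal D_j$ or of $t_0$. Let $t_0\to-\infty$ and apply Lemma 1(c) to a diagonal sequence. We find that $u$ is a solution on $\bigcup_t\Omega_t$. It is complete, since $\overline\Omega_t\subset\Omega_{t'}$ for $t'<t$.

By Theorems 1 and 2, $u=u_\mu$ after a rigid motion and a scaling. The symmetry was noted in Remark 2. By Lemma 7, $u_\mu\ge\phi_\mu-C$ in $\Sigma$, and $u_\mu\le\phi_\mu+C$ on $\{z=0\}$. Moreover,
\[
r^{-1}\phi_\mu(ry)\to\max_{e\in\supp\mu}e\cdot y
\]
locally uniformly as $r\to\infty$. This gives \eqref{squash}. It also shows that the sublevel sets are bounded exactly when $\supp\mu$ lies in no closed hemisphere. \qed

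\medskip
\emph{Proof of Corollary 2.} We use the device from \cite{Chen} of adding a linear variable. Write $y=(y',y_n)$ and set
\[
u(y,z)=\ell^{-1-\alpha}\big(f(\ell y',\ell z)+\ell y_n\big).
\]
Then $L_1(f)=1$ if and only if $L_0(u)=1$. So the translating solutions in question correspond to the complete solutions in $\Sigma$ which satisfy
\[
u(y',y_n+\tau,z)=u(y,z)+\ell^{-\alpha}\tau\quad\text{for all }\tau .
\]
By \eqref{rule} and Theorem 1, $u_\mu$ has this property if and only if $\mu$ is supported in $\{e_n=\ell^{-\alpha}\}$. This subset of $S^{n-1}$ is empty if $\ell<1$.

When $n=2$, the subset consists of one point if $\ell=1$ and of two points if $\ell>1$. A point mass gives $u=e\cdot y+G(z)+c$, so the graph of $f$ is a cylinder. For $\ell>1$ the two cylinders are exchanged by a reflection. By \eqref{rule}, any two measures that charge both points give translates of the same graph. This graph is the wing. \qed

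\end{document}
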